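# A flat Drinfeld–Grinberg–Kazhdan theorem for arc spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a scheme of finite type over a field. We prove that the reduced space of non-degenerate arcs on $X$ is covered by flat open morphisms from schemes $Y\times\mathbb A^\infty$, with $Y$ of finite type. Such a morphism can be chosen to be a formal isomorphism at any prescribed point. It follows that the reduced local ring at a stable point is Noetherian, which answers a question of Reguera. We also obtain a corrected form of Ngô's slice theorem, with no complete intersection hypothesis, and show that the original form fails over every field.

## 1. Introduction

Let $k$ be any field and $X$ a $k$-scheme of finite type. We assume that $X$ has no isolated points, as these play no role. Write $LX$ for the arc space. Let $L^\bullet X\subset LX$ be the open subscheme of *non-degenerate* arcs, those whose generic point maps to the smooth locus of $X$. Put $\mathbb A^\infty=\operatorname{Spec}k[\xi_1,\xi_2,\dots]$.

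Following [Dr], a *test ring* over a field $K\supset k$ is a local $K$-algebra $R$ with residue field $K$ and nilpotent maximal ideal $\mathfrak m_R$. The formal neighbourhood $\widehat W_w$ of a point $w\in W(K)$ is the functor of its deformations over test rings. We put $D(R)=\mathfrak m_R$ and $D^\infty(R)=\mathfrak m_R^{\mathbb N}$. A *geometric point* has values in an algebraically closed field.

### Previous results

Grinberg–Kazhdan [GK] and Drinfeld [Dr] proved that every $\gamma\in L^\bullet X(k)$ has a *finite model*. This is a pointed scheme $(W,w)$ of finite type with $\widehat{LX}_\gamma\cong\widehat W_w\times D^\infty$. Several papers seek to go beyond a single formal neighbourhood.

* Ngô [Ng, Theorem 1.3] states that, if $X$ is a local complete intersection, every $\gamma\in L^\bullet X(k)$ has a *good slice*. This is a pointed morphism $\phi:(Y,y)\to(LX,\gamma)$, with $Y$ of finite type, such that
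$$\widehat Y_{y'}\times D^\infty\cong\widehat{LX}_{\phi(y')}\times D^\infty$$
for every field-valued point $y'$ of $Y$.
* Bouthier [Bo], over an algebraically closed field, covers $L^\bullet X$ by pro-smooth morphisms whose sources have nilpotent closed immersions into schemes $T\times\mathbb A^\infty$. His schemes $T$ are not Noetherian in general.
* Chiu [Ch], over a perfect field, extends the formal decomposition to non-rational points, uniformly along a locally closed subscheme of $LX$.

A point $\alpha\in L^\bullet X$ is *stable* if it is the generic point of an irreducible constructible subset of $LX$. Reguera [Re1] proved that $\widehat{\mathcal O}_{LX,\alpha}$ is then Noetherian; see [DMO] for imperfect fields. The ring $\mathcal O_{LX,\alpha}$ need not be Noetherian, and she asked in [Re2] whether its reduction is.

The best result on this question that I know is due to Chiu, de Fernex and Docampo, who restate the question in [CdFD, §8]. For varieties over a perfect field they show that $\mathcal O_{LX,\alpha}$ has a finitely generated maximal ideal, a topologically Noetherian spectrum, and dimension at most its embedding dimension.

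### New results

**Theorem A (flat charts).** *Let $\alpha$ be any point of $L^\bullet X$. There are an affine $k$-scheme $Y$ of finite type and a morphism*
$$\pi:Z=Y\times\mathbb A^\infty\longrightarrow(L^\bullet X)_{\rm red}$$
*with the following properties.*

1. *$\pi$ is flat and open.*
2. *There is a point $\zeta\in Z$ over $\alpha$ such that $\mathcal O_{LX,\alpha}/\mathfrak m_\alpha^j\to\mathcal O_{Z,\zeta}/\mathfrak m_\zeta^j$ is an isomorphism for all $j\ge1$.*
3. *For every geometric point $\zeta'$ of $Z$ there are non-degenerate arcs $\gamma_1,\dots,\gamma_\rho$, with $\rho\geq 0$, and an isomorphism*
$$\widehat Z_{\zeta'}\cong\widehat{LX}_{\pi(\zeta')}\times\widehat{LX}_{\gamma_1}\times\dots\times\widehat{LX}_{\gamma_\rho}$$
*under which $\pi$ is the first projection.*

The main new assertion is (1). By it, one scheme of finite type controls a whole Zariski neighbourhood of $\alpha$, including the uncompleted local rings.

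If $\alpha$ is $k$-rational, so is $\zeta=(y,\xi)$. The morphism $\phi=\pi(-,\xi):Y\to LX$ then sends $y$ to $\alpha$, and at every geometric point $y'$ of $Y$ we have
$$\widehat Y_{y'}\times D^\infty\cong\widehat{LX}_{\phi(y')}\times\prod_{j=1}^{\rho}\widehat{LX}_{\gamma_j},\tag{1.1}$$
with $\rho=0$ at $y$. This is the corrected slice theorem, valid for arbitrary $X$.

**Theorem B.**

1. *If $\alpha$ is stable, then $(\mathcal O_{LX,\alpha})_{\rm red}$ is Noetherian and $\dim\mathcal O_{LX,\alpha}=\dim\widehat{\mathcal O}_{LX,\alpha}$.*
2. *For every $\alpha\in L^\bullet X$, the ideal $\bigcap_j\mathfrak m_\alpha^j$ is the nilradical of $\mathcal O_{LX,\alpha}$.*
3. *Every affine open subscheme of $(L^\bullet X)_{\rm red}$ has a coherent coordinate ring.*
4. *Let $\mathcal P$ be one of the properties reduced, normal, Cohen–Macaulay, Gorenstein, complete intersection. The points of $L^\bullet X$ whose geometric finite models have $\mathcal P$ form a Zariski open set.*

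The last theorem shows that the extra factors in (1.1) cannot be removed.

**Theorem C.**

1. *Suppose that $\gamma\in L^\bullet X(k)$ has a finite model $(W,w)$ such that $\Omega_{W/k}$ is not free at $w$. Then $\gamma(t^r)$ has no good slice for $r>\dim X$. In particular, over any field, the arc $(t^4,0,0,0)$ on the hypersurface $x_1x_2=x_3x_4$ is a counterexample to* [Ng, Theorem 1.3].
2. *Let $X$ be a variety over an algebraically closed field of characteristic $0$. Every $\gamma\in L^\bullet X(k)$ has a good slice if and only if all formal branches of $X$ at closed points are smooth. For normal $X$, this means that $X$ is smooth.*

The gap in [Ng] is in Lemma 7.2. Its proof uses that being a "formal equivalence on formal completions" is preserved by base change of finite type. The inclusion $\{0\}\subset\mathbb A^1$ is such an equivalence, but its base change $\{ab=0\}\subset\mathbb A^2$ is not.

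**Sources of the method.** The scheme $Z$ is a variant of Drinfeld's scheme in [Dr, §3], and Lemmas 3.1 and 3.2 adapt his arguments. The algebras $A^{[q]}$ below are versions of the commutative factorization algebras of Beilinson and Drinfeld [BD, §3.4], where flatness along diagonals appears in characteristic $0$. The key new step is Theorem 2.4.

## 2. A flatness theorem

An *HS-algebra* is a $k$-algebra $A$ with $k$-linear maps $D_i:A\to A$, for $i\ge0$, such that
$$D_0=\mathrm{id},\qquad D_i(ab)=\sum_jD_j(a)D_{i-j}(b),\qquad D_iD_j=\tbinom{i+j}{i}D_{i+j}.$$
The free HS-algebra on a set $\Sigma$ is the polynomial ring $k[D_i\sigma:\sigma\in\Sigma,\ i\ge0]$. If $X$ is affine, $\mathcal O(LX)$ is an HS-algebra, and $\operatorname{Hom}_{HS}(\mathcal O(LX),C)=X(C)$ for every HS-algebra $C$. This is the usual presentation of arc spaces by Hasse–Schmidt derivatives [Vo].

Let $R$ be a $k$-algebra and $q\in R[t]$ a monic polynomial. Put
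$$R\langle q\rangle=\varprojlim_m R[t]/(q^m).$$
Every element has a unique expansion $\sum_{i\ge0} b_iq^i$ with $b_i\in R[t]$ and $\deg b_i<\deg q$. So $q$ is a non-zero-divisor, and $R\langle q\rangle/(q^m)=R[t]/(q^m)$. An element is a unit if and only if its *norm*, the determinant of its action on $R[t]/(q)$, is a unit of $R$.

The Hasse derivatives in $t$ make $R\langle q\rangle$ an HS-algebra. For $q=t$, evaluation at $0$ gives a bijection
$$\operatorname{Hom}_{HS}(A,R[[t]])=\operatorname{Hom}_k(A,R),\tag{2.1}$$
whose inverse sends $\chi$ to $a\mapsto\sum\chi(D_ia)t^i$.

Fix a $k$-algebra $S$ and a monic $q\in S[t]$. For an HS-algebra $A$, the functor $R\mapsto\operatorname{Hom}_{HS}(A,R\langle q\rangle)$ on $S$-algebras is represented by an $S$-algebra $A^{[q]}$. Indeed, if $A$ is free, the $q$-adic expansion shows that $A^{[q]}$ is a polynomial ring over $S$. A general $A$ is a coequalizer of free HS-algebras, and $A^{[q]}$ is the corresponding coequalizer.

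Let $S\to K$ be a geometric point, and let $a_0,\dots,a_\rho\in K$ be the distinct roots of $q$. For a $K$-algebra $R$ we have $R\langle q\rangle=\prod_jR[[t-a_j]]$. By (2.1), with $A_K=A\otimes_kK$,
$$A^{[q]}\otimes_SK\cong A_K\otimes_K\dots\otimes_KA_K\qquad(\rho+1\text{ factors}),\tag{2.2}$$
functorially in $A$. If $t$ divides $q$, the maps $R\langle q\rangle\to R[[t]]$ induce a homomorphism $A\to A^{[q]}$. In (2.2) it gives the factor belonging to the root $0$.

**Lemma 2.1.** *Let $S$ be Noetherian, $C$ an $S$-algebra, and $E$ a complex of flat $C$-modules in homological degrees $\ge0$. Suppose that, for every prime $\mathfrak p\subset S$, the complex $E\otimes_S\kappa(\mathfrak p)$ is a resolution of a flat $C\otimes_S\kappa(\mathfrak p)$-module. Then $E$ is a resolution of a flat $C$-module.*

*Proof.* Call a $C$-module $N$ good if $H_i(E\otimes_CN)=0$ for all $i>0$. It suffices to show that all modules are good. Good modules are closed under extensions, filtered colimits, and kernels of surjections between good modules. By hypothesis, all $C\otimes_S\kappa(\mathfrak p)$-modules are good.

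Suppose that some module is not good. Choose an ideal $\mathfrak a\subset S$ maximal among those that annihilate such a module, and let $N$ be one that it annihilates. If $ab\in\mathfrak a$ with $a,b\notin\mathfrak a$, then $aN$ and $N/aN$ are good, which is impossible. So $\mathfrak a$ is prime.

The kernel and cokernel of $N\to N\otimes_S\kappa(\mathfrak a)$ are filtered unions of submodules killed by ideals strictly larger than $\mathfrak a$. Hence they are good. The target is good, so the image is good, and then so is $N$. This is a contradiction. ∎

**Proposition 2.2.** *If $S$ is Noetherian and $t$ divides $q$, then $A^{[q]}$ is flat over $A\otimes_kS$.*

*Proof.* Let $P_\bullet\to A$ be the standard simplicial resolution given by the free–forgetful adjunction between HS-algebras and sets. Each $P_m$ is free, and the associated chain complex is a resolution of $A$.

The chain complex of $P_\bullet^{[q]}$ consists of free $S$-modules. Its $H_0$ is the coequalizer of $P_1^{[q]}\rightrightarrows P_0^{[q]}$, which is $A^{[q]}$. By (2.2), its geometric fibres over $S$ are levelwise tensor powers of $P_\bullet\otimes_kK$. These have no higher homology, by the Eilenberg–Zilber and Künneth theorems. Lemma 2.1 with $C=S$ shows that $A^{[q]}$ is flat over $S$.

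Now let $C=A\otimes_kS$, and let $E$ be a free $C$-resolution of $A^{[q]}$. Since $C$ and $A^{[q]}$ are $S$-flat, $E\otimes_S\kappa(\mathfrak p)$ is a resolution of $A^{[q]}\otimes_S\kappa(\mathfrak p)$. This module is flat over $A\otimes_k\kappa(\mathfrak p)$, by (2.2) and faithfully flat descent. Apply Lemma 2.1 again. ∎

The next lemma is a standard kind of acyclicity criterion. We include the proof because our modules are not finitely generated.

**Lemma 2.3.** *Let $S$ be a regular Noetherian ring and $E$ a bounded complex of flat $S$-modules. Suppose that $H_i(E\otimes_S\kappa(\mathfrak p))=0$ for all primes $\mathfrak p$ and all $i>\operatorname{ht}\mathfrak p$. Then $H_i(E)=0$ for $i>0$.*

*Proof.* We may assume that $E$ is not exact. Let $i$ be maximal with $H=H_i(E)\ne0$. Let $\mathfrak p$ be an associated prime of $H$, and put $m=\operatorname{ht}\mathfrak p$. In the spectral sequence
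$$\operatorname{Tor}_a^{S_\mathfrak p}(H_b(E)_\mathfrak p,\kappa(\mathfrak p))\Longrightarrow H_{a+b}(E\otimes_S\kappa(\mathfrak p)),$$
all terms with $a>m$ or $b>i$ vanish. Hence
$$H_{i+m}(E\otimes_S\kappa(\mathfrak p))\cong\operatorname{Tor}_m^{S_\mathfrak p}(H_\mathfrak p,\kappa(\mathfrak p)).$$
By the Koszul resolution of $\kappa(\mathfrak p)$, the right side is the submodule of $H_\mathfrak p$ killed by $\mathfrak p$. This is non-zero, so $i\le0$. ∎

**Theorem 2.4.** *Let $A$ be an HS-algebra and $h\in A$ a non-zero-divisor. Put*
$$S=k[p_0,\dots,p_{d-1}],\qquad p=t^d+\sum_{i<d}p_it^i,\qquad q=tp,\qquad M=A^{[q]}.$$
*Let $\psi:A\to M\langle q\rangle$ be the universal HS-homomorphism, and let $\sum_{i<d}r_it^i$ be the class of $\psi(h)$ in $M\langle q\rangle/(p)=M[t]/(p)$. Then $M/(r_0,\dots,r_{d-1})$ is flat over $A$.*

*Proof.* By Proposition 2.2, the Koszul complex $\operatorname{Kos}(r_0,\dots,r_{d-1};M)$ consists of flat $A$-modules. We claim that, for every $A$-module $N$, the complex
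$$E=\operatorname{Kos}(r_0,\dots,r_{d-1};M)\otimes_AN$$
has no homology in positive degrees. The case $N=A$ then shows that the Koszul complex is a flat resolution of $M/(r_0,\dots,r_{d-1})$. The general case shows that all higher Tor groups of this module vanish.

The terms of $E$ are $S$-flat. Indeed, the functor
$$Q\longmapsto(M\otimes_AN)\otimes_SQ=M\otimes_{A\otimes_kS}(N\otimes_kQ)$$
on $S$-modules is exact by Proposition 2.2. So it suffices to check the fibre condition of Lemma 2.3.

Let $\mathfrak p\subset S$ be a prime and $K$ an algebraic closure of $\kappa(\mathfrak p)$. In $K[t]$ write
$$p=t^{d_0}\prod_{j=1}^\rho(t-a_j)^{d_j},$$
where the $a_j$ are distinct and non-zero, $d_0\ge0$, and $d_j\ge1$ for $j\geq1$. Since $\kappa(\mathfrak p)\subset k(a_1,\dots,a_\rho)$, we have
$$\operatorname{ht}\mathfrak p=d-\operatorname{trdeg}_k\kappa(\mathfrak p)\ge d-\rho.\tag{2.3}$$

Put $a_0=0$ and $c_i=D_ih$. The expansion of $\psi(h)$ at $a_j$ is $\sum_ic_i^{(j)}(t-a_j)^i$, where $c_i^{(j)}$ is $c_i$ placed in the $j$-th factor of (2.2). By the Chinese remainder theorem, the sequences $(r_i)_{i<d}$ and $(c_i^{(j)})_{0\le j\le\rho,\ i<d_j}$ differ by an invertible matrix over $K$. Therefore
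$$E\otimes_SK\cong\operatorname{Kos}(c_0,\dots,c_{d_0-1};N\otimes_kK)\otimes_K\bigotimes_{j=1}^\rho\operatorname{Kos}(c_0,\dots,c_{d_j-1};A_K).$$

The first factor lies in degrees $\le d_0$. For $j\ge1$, the $j$-th factor has no homology in its top degree $d_j$, because $c_0=h$ is a non-zero-divisor on $A_K$. By Künneth, the homology of $E\otimes_SK$ lies in degrees at most
$$d_0+\sum_{j=1}^\rho(d_j-1)=d-\rho.$$
By (2.3), this is at most $\operatorname{ht}\mathfrak p$. ∎

## 3. Proof of Theorem A

### The construction

Replace $X$ by an affine neighbourhood of the centre of $\alpha$. Let $\eta\in X$ be the image of the generic point of the arc. Then $X$ is smooth at $\eta$, of some relative dimension $n\ge1$.

Embed $X$ in $\mathbb A^{n+l}$ with ideal $I$. By the Jacobian criterion, we can split the coordinates as $z=(x,v)$, with $x\in\mathbb A^n$ and $v\in\mathbb A^l$, and find $f=(f_1,\dots,f_l)\in I^l$ and $g\in k[z]$ such that
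$$gI\subset(f),\qquad h(\eta)\ne0,\qquad\text{where }h=g\det(\partial f/\partial v).$$
The open subscheme $X_h=\{h\neq0\}$ is smooth.

Put $c_i=D_ih\in\mathcal O(LX)$. Let $U_e\subset LX$ be the affine locally closed subscheme on which $c_0=\dots=c_{e-1}=0$ and $c_e$ is invertible. Let $U=\bigcup_i\{c_i\neq0\}$. This is an open subscheme of $L^\bullet X$, and as a set it is the union of the $U_e$. We have $\alpha\in U_d$ for some $d$.

For any $d\geq 0$, define
$$Z_d(R)=\{(p,z):\ p\in R[t]\text{ monic of degree }d,\ z\in X(R\langle tp\rangle),\ h(z)\in p\,R\langle tp\rangle^\times\}.$$
The homomorphism $R\langle tp\rangle\to R[[t]]$ defines $\pi:Z_d\to LX$. Its image lies in $U_0\cup\dots\cup U_d$.

**Lemma 3.1.** *We have $Z_d\cong Y_d\times\mathbb A^\infty$, with $Y_d$ affine of finite type over $k$.*

*Proof.* Put $q=tp$, $C=\partial f/\partial v$ and $B=t\,g\operatorname{adj}(C)$. Then $BC=CB=th\cdot\mathrm{Id}$. Every $z=(x,v)\in R\langle q\rangle^{n+l}$ can be written uniquely as
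$$x=\bar x+q^3\xi,\qquad v=\bar v+q^2\theta,$$
where $\bar x$ and $\bar v$ are polynomial vectors of degrees $<3\deg q$ and $<2\deg q$ respectively. Put $\bar z=(\bar x,\bar v)$.

We have $h(z)\equiv h(\bar z)$ modulo $q^2=p\cdot tq$. So $h(z)\in pR\langle q\rangle^\times$ if and only if
$$h(\bar z)=pu\quad\text{with }u\in R[t]\text{ invertible modulo }q.\tag{3.1}$$
Assume this. Then $g(z)$ is a non-zero-divisor, so $z\in X(R\langle q\rangle)$ if and only if $f(z)=0$. Also $B(\bar z)$ is injective, since $C(\bar z)B(\bar z)=qu\cdot\mathrm{Id}$. Taylor's formula gives
$$B(\bar z)f(z)=B(\bar z)f(\bar z)+q^3\Big(u\theta+B(\bar z)\frac{\partial f}{\partial x}(\bar z)\,\xi+q\,G(\xi,\theta)\Big),$$
where $G$ is a polynomial map with coefficients in $R[t]$. Thus $f(z)=0$ if and only if
$$B(\bar z)f(\bar z)=q^3b\quad\text{for some }b\in R[t]^l\tag{3.2}$$
and
$$\theta=-u^{-1}\Big(b+B(\bar z)\frac{\partial f}{\partial x}(\bar z)\,\xi+q\,G(\xi,\theta)\Big).$$
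For each $\xi$, the last equation has a unique solution $\theta$, because its right side is a $q$-adic contraction.

Conditions (3.1) and (3.2) require certain remainders to vanish and the norm of $u$ to be invertible. So they define an affine scheme $Y_d$ of finite type, parametrizing the triples $(p,\bar x,\bar v)$. The $q$-adic coefficients of $\xi$ give the factor $\mathbb A^\infty$. ∎

### Formal properties

**Lemma 3.2.**

(a) *Let $\gamma\in LX(R)$. Suppose that $c_0(\gamma),\dots,c_{d-1}(\gamma)$ are nilpotent and that $c_d(\gamma)$ is a unit. Then $\gamma$ has exactly one preimage in $Z_d(R)$.*

(b) *Let $(p,z)$ be a geometric point of $Z_d$. Let $a_0=0,a_1,\dots,a_\rho$ be the distinct roots of $tp$, and let $\gamma_j(t)=z(a_j+t)$ be the component of $z$ at $a_j$. Then the $\gamma_j$ are non-degenerate, and taking components gives an isomorphism*
$$\widehat{(Z_d)}_{(p,z)}\cong\prod_{j=0}^\rho\widehat{LX}_{\gamma_j}.$$

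*Proof.* (a) Let $J\subset R$ be the nilpotent ideal generated by $c_0(\gamma),\dots,c_{d-1}(\gamma)$. By Weierstrass preparation, there is a unique monic $p\equiv t^d \pmod J$ with $h(\gamma)\in pR[[t]]^\times$. For this $p$ we have $R\langle tp\rangle=R[[t]]$, so $(p,\gamma)$ is a preimage.

If $(p',z)$ is any preimage, then $p'\in h(\gamma)R[[t]]^\times$. So $t^d$ divides $p'$ modulo $J$, which means $p'\equiv t^d\pmod J$. Hence $p'=p$ and $z=\gamma$.

(b) Write $p=\prod_j(t-a_j)^{d_j}$. The series $h(\gamma_j)$ has order $d_j$, so $\gamma_j$ is non-degenerate.

A deformation $\tilde p$ of $p$ over a test ring $R$ factors uniquely as $\prod\tilde p_j$, where $\tilde p_j$ is monic and lifts $(t-a_j)^{d_j}$. Moreover $R\langle t\tilde p\rangle=\prod_jR[[t-a_j]]$. So a deformation of $z$ is a tuple of deformations $\tilde\gamma_j$ of the $\gamma_j$. The condition on $h$ says that $\tilde p_j(a_j+t)$ is the Weierstrass polynomial of $h(\tilde\gamma_j)$. Every tuple $(\tilde\gamma_j)$ therefore determines exactly one $\tilde p$. ∎

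Take $Z=Z_d$ and $Y=Y_d$, where $\alpha\in U_d$. Part (b) gives Theorem A(3). By part (a), $\pi$ becomes an isomorphism after base change to
$$\operatorname{Spec}\ \mathcal O(LX)[1/c_d]\big/(c_0,\dots,c_{d-1})^j$$
for every $j\geq1$. Since $c_0,\dots,c_{d-1}\in\mathfrak m_\alpha$, this gives Theorem A(2). The case $j=1$ reads
$$\pi^{-1}(U_d)\xrightarrow{\ \sim\ }U_d.\tag{3.3}$$

### Flatness

Let $A$ be the image of the HS-homomorphism
$$\mathcal O(LX)\to\mathcal O(L(X_h))=\mathcal O(LX)[1/h].$$
It is an HS-algebra in which $h$ is a non-zero-divisor. It is reduced, because $X_h$ is smooth.

Let $(p,z)\in Z_d(R)$ and $q=tp$. The HS-homomorphism $\mathcal O(LX)\to R\langle q\rangle$ given by $z$ sends $h$ to a non-zero-divisor. It therefore factors through $A$. So $\pi$ factors through $\operatorname{Spec}A$, and in the notation of Theorem 2.4,
$$\mathcal O(Z_d)=\big(A^{[q]}/(r_0,\dots,r_{d-1})\big)[1/\nu],$$
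where $\nu$ is the norm of $\psi(h)/p$. By that theorem, $Z_d\to\operatorname{Spec}A$ is flat.

Applying (3.3) to every $Z_e$ shows that the closed subscheme $\operatorname{Spec}A\subset LX$ contains every point of $U$. Since $A$ is reduced, $U\cap\operatorname{Spec}A=U_{\rm red}$. Thus $\pi$ is a flat morphism to $(L^\bullet X)_{\rm red}$.

### Openness

Let $e\le d$, and suppose that $(p,z)\in Z_d(R)$ maps to $U_e(R)$. Then $p\in t^eR[[t]]^\times$, so $p=t^ep'$ with $p'(0)\in R^\times$. Consequently $R\langle tp\rangle=R[[t]]\times R\langle p'\rangle$. This gives an isomorphism over $U_e$,
$$\pi^{-1}(U_e)\cong U_e\times_kZ'.$$
Here $Z'$ parametrizes pairs $(p',z')$ with $p'$ monic of degree $d-e$, $p'(0)$ invertible, $z'\in X(R\langle p'\rangle)$, and $h(z')\in p'R\langle p'\rangle^\times$. It is an affine scheme, being a principal open subset of a closed subscheme of $\operatorname{Spec}\mathcal O(LX)^{[p']}$.

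A projection from a product over a field is open. So, if $V\subset Z_d$ is a quasi-compact open set, each $\pi(V)\cap U_e$ is a quasi-compact open subset of $U_e$. Hence $\pi(V)$ is constructible in $\operatorname{Spec}A$. By flatness it is stable under generization, so it is open. This completes the proof of Theorem A. ∎

## 4. Proof of Theorem B

We need the following known cancellation lemma; compare [BNS, §1].

**Lemma 4.1.** *Let $(W,w)$ and $(W',w')$ be pointed schemes of finite type over a field $K$. If there is a formally smooth morphism $\widehat W_w\times D^\infty\to\widehat W'_{w'}$, then $\widehat W_w\times D^a\cong\widehat W'_{w'}\times D^b$ for some finite $a,b$. In particular, this holds if $\widehat W_w\times D^\infty\cong\widehat W'_{w'}\times D^\infty$.*

*Proof.* Choose a finite-dimensional subspace $V\subset K^{\mathbb N}$ such that $T_wW\oplus V\to T_{w'}W'$ is onto. It defines a subfunctor $D^a\subset D^\infty$, namely $R\mapsto V\otimes\mathfrak m_R$.

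Let $R'\to R$ be a small extension of Artinian test rings. Let $(s,v)$ be an $R$-point of $\widehat W_w\times D^a$, and let $\tau$ be a lift of its image to $R'$. Then $s$ lifts by hypothesis, and $v$ lifts because $D^a$ is smooth. Adjusting this lift by a tangent vector makes its image equal to $\tau$.

So $\widehat W_w\times D^a\to\widehat W'_{w'}$ is formally smooth. The complete local ring of its source is therefore a power series ring over that of its target. ∎

For a point $\alpha$, take $\pi$ and $\zeta$ as in Section 3. The local homomorphism
$$(\mathcal O_{LX,\alpha})_{\rm red}\longrightarrow\mathcal O_{Z,\zeta}\tag{4.1}$$
is faithfully flat.

**Proof of (1).** Let $T$ be a constructible set with generic point $\alpha$. By (3.3), the constructible set $T'=\pi^{-1}(T\cap U_d)$ has generic point $\zeta$. Being constructible, $T'$ is the preimage of a subset of $Y\times\mathbb A^m$ for some $m$. So $T'$ contains the whole fibre of $Z\to Y\times\mathbb A^m$ through $\zeta$, and $\zeta$ is the generic point of that fibre.

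It follows that $\mathcal O_{Z,\zeta}$ is a localization of the Noetherian ring
$$\mathcal O(Y\times\mathbb A^m)\otimes_kk(\xi_{m+1},\xi_{m+2},\dots).$$
By faithfully flat descent along (4.1), $(\mathcal O_{LX,\alpha})_{\rm red}$ is Noetherian.

The isomorphisms of Theorem A(2) factor through the reduction. So $\mathcal O_{LX,\alpha}$ and its reduction have the same completion. The equality of dimensions follows.

**Proof of (2).** We first show that $\bigcap_j\mathfrak m_\zeta^j=0$. The ring $\mathcal O_{Z,\zeta}$ is the union of a sequence of local rings of the schemes $Y\times\mathbb A^m$. Each step has the form $(O,\mathfrak m)\to(O',\mathfrak m')$, where $O'=O[\xi]_P$ and $P$ lies over $\mathfrak m$. By Krull's intersection theorem, it suffices to show that $\mathfrak m'^j\cap O=\mathfrak m^j$.

If $P=\mathfrak mO[\xi]$, this follows from faithful flatness. Otherwise $P=(\mathfrak m,F)$ with $F$ monic. Then $O'$ is faithfully flat over $O[F]_{(\mathfrak m,F)}$, and $\mathfrak m'=(\mathfrak m,F)O'$. So an element of $\mathfrak m'^j\cap O$ lies in $(\mathfrak m,F)^jO[F]_{(\mathfrak m,F)}$. Setting $F=0$ shows that it lies in $\mathfrak m^j$.

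By Theorem A(2), $\bigcap_j\mathfrak m_\alpha^j$ is therefore the kernel of $\mathcal O_{LX,\alpha}\to\mathcal O_{Z,\zeta}$. Since (4.1) is injective, this kernel is the nilradical.

**Proof of (3).** Let $\operatorname{Spec}C$ be open in $(L^\bullet X)_{\rm red}$. The charts are open maps, so $\operatorname{Spec}C$ is the union of the images of finitely many principal open subsets of charts. This gives a faithfully flat map $C\to C'$, where $C'$ is a finite product of localizations of polynomial rings over Noetherian rings. Such a ring $C'$ is coherent.

If $\mathfrak a\subset C$ is a finitely generated ideal, then $\mathfrak a\otimes_CC'=\mathfrak aC'$ is finitely presented. By descent, so is $\mathfrak a$.

**Proof of (4).** Each property $\mathcal P$ is unaffected by completion, by smooth factors, and by extension of algebraically closed fields. By Lemma 4.1, it does not depend on the choice of geometric finite model.

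Suppose that it holds for $\alpha$. Let $V\subset Y$ be the open set on which $Y$ has $\mathcal P$ geometrically. Then $\zeta\in V\times\mathbb A^\infty$, so $\pi(V\times\mathbb A^\infty)$ is an open neighbourhood of $\alpha$.

Let $\alpha'$ be the image of a geometric point $(y',\xi')$ of $V\times\mathbb A^\infty$. By Theorem A(3) and Lemma 4.1, $\widehat Y_{y'}$ is, up to smooth factors, a product of finite models, one of which is a model of $\alpha'$. The property $\mathcal P$ descends along the flat projection to that factor. ∎

## 5. Proof of Theorem C

We show that the formal neighbourhood of a single arc has at most $\dim X$ direct factors with non-free differentials, whereas a model of $\gamma(t^r)$ has nearby points with $r$ such factors.

**Lemma 5.1.** *Let $\delta\in L^\bullet X(k)$. Suppose that*
$$\widehat{LX}_\delta\cong\widehat{(W_1)}_{w_1}\times\dots\times\widehat{(W_r)}_{w_r}\times D^\infty,$$
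*where each $W_i$ is of finite type and $\Omega_{W_i/k}$ is not free at $w_i$. Then $r\le\dim X$.*

*Proof.* Let $F$ be a formal neighbourhood and $\Gamma\in F(R)$. Let $E(\Gamma)\subset F(k[\epsilon])$ be the image, under $R[\epsilon]\to k[\epsilon]$, of the fibre of $F(R[\epsilon])\to F(R)$ over $\Gamma$. This construction respects isomorphisms and products. If $\Gamma$ is constant, $E(\Gamma)$ is the whole tangent space.

For $F=\widehat{LX}_\delta$, the tangent space is
$$T=\operatorname{Hom}_{k[[t]]}(\delta^*\Omega_{X/k},k[[t]]).$$
Since $\delta$ is non-degenerate, this is a free $k[[t]]$-module of rank at most $\dim X$. The set $E(\Gamma)$ is the image of $\operatorname{Hom}_{R[[t]]}(\Gamma^*\Omega_{X/k},R[[t]])$. Hence it is a $k[[t]]$-submodule of $T$.

Now fix $i$. Write $(O,\mathfrak m)$ for the local ring of $W_i$ at $w_i$, and $\Omega=\Omega_{O/k}$. Let $\sigma_i$ be the tautological point with values in $R=O/\mathfrak m^N$. Then $E(\sigma_i)$ is the image of $\operatorname{Hom}_O(\Omega,R)\to\operatorname{Hom}_O(\Omega,k)=T_{w_i}W_i$.

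We claim that $E(\sigma_i)\ne T_{w_i}W_i$ for some $N$. Choose a surjection $O^b\to\Omega$ with $b$ minimal. If $E(\sigma_i)=T_{w_i}W_i$, there is a map $\Omega\to R^b$ such that the composite $R^b\to\Omega\otimes R\to R^b$ is the identity modulo $\mathfrak m$. The composite is then invertible, so $\ker(O^b\to\Omega)\subset\mathfrak m^NO^b$. If this held for all $N$, then $\Omega$ would be free. This proves the claim.

Choose such an $N$. Let $\Gamma_i$ be the point of $\widehat{LX}_\delta$ that equals $\sigma_i$ in the $i$-th factor and is constant in the others. Then
$$T/E(\Gamma_i)\cong T_{w_i}W_i/E(\sigma_i)\neq0,$$
and the product decomposition shows that
$$T\longrightarrow\bigoplus_{i=1}^rT/E(\Gamma_i)$$
is surjective. This map is $k[[t]]$-linear. By Nakayama's lemma its target needs at least $r$ generators. Hence $r\le\dim X$. ∎

**Proof of Theorem C(1).** By base change we may assume that $k$ is algebraically closed. We will use the slice condition only at $k$-points.

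Choose $h$ as in Section 3 for the arc $\gamma$, and let $d=\operatorname{ord}_th(\gamma)$. Since $W$ is singular at $w$, we have $d\ge1$. Choose distinct $b_1=0,b_2,\dots,b_r\in k$, and put
$$P=\prod_{i=1}^r(t-\lambda b_i)\in R[t],\qquad R=k[\lambda].$$
Since $P\mid tP^d\mid P^{d+1}$, the substitution $t\mapsto P$ defines a homomorphism $k[[t]]\to R\langle tP^d\rangle$. The pair $(P^d,\gamma(P))$ is an $R$-point of $Z_{rd}$. Projecting it to $Y=Y_{rd}$ gives a morphism $\mathbb A^1\to Y$, written $\lambda\mapsto y_\lambda$.

For $\lambda=0$, Lemma 3.2(b) shows that $(Y,y_0)$ is a finite model of $\gamma(t^r)$. For $\lambda\ne0$, the polynomial $P$ has $r$ simple roots, one of them $0$. At each root, the component of $\gamma(P)$ is a reparametrization of $\gamma$ by an automorphism of $k[[t]]$. Hence
$$\widehat Y_{y_\lambda}\times D^\infty\cong(\widehat{LX}_\gamma)^r\cong(\widehat W_w)^r\times D^\infty\qquad(\lambda\ne0).\tag{5.1}$$

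Suppose that $\phi:(Y',y')\to(LX,\gamma(t^r))$ is a good slice. Shrinking $Y'$, we may assume that $\phi(Y')\subset L^\bullet X$. By Lemma 4.1, for suitable $a$ and $b$, the schemes $Y\times\mathbb A^a$ and $Y'\times\mathbb A^b$ have isomorphic complete local rings at $(y_0,0)$ and $(y',0)$. By Artin approximation [Ar, Corollary 2.6], these two points have a common étale neighbourhood $V$.

The image of $V$ in $Y$ is open and contains $y_0$. So it contains $y_\lambda$ for some $\lambda\in k^\times$. Lift $y_\lambda$ to a $k$-point of $V$, and let $y''$ be its image in $Y'$. The slice condition and (5.1) give
$$\widehat{LX}_{\phi(y'')}\times D^\infty\cong\widehat Y'_{y''}\times D^\infty\cong(\widehat W_w)^r\times D^\infty.$$
The left side is isomorphic to $\widehat{LX}_{\phi(y'')}$, since this arc has a finite model. Lemma 5.1 gives $r\le\dim X$, a contradiction.

For the hypersurface $x_1x_2=x_3x_4$ and the arc $\gamma=(t,0,0,0)$, the node $x_3x_4=0$ is a finite model [Dr, §2.3]. Its module of differentials is not free at the origin, in any characteristic. Here $\dim X=3$, so we may take $r=4$. ∎

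**Proof of Theorem C(2).** A formal branch at a closed point $x$ is an irreducible component of $\operatorname{Spec}\widehat{\mathcal O}_{X,x}$. Bourqui and Sebag [BS] proved that $\gamma\in L^\bullet X(k)$ satisfies $\widehat{LX}_\gamma\cong D^\infty$ if and only if the formal branch containing $\gamma$ is smooth. So, if all branches are smooth, $Y=\operatorname{Spec}k$ is a good slice at every $\gamma$.

Suppose that some branch is singular. Its generic point maps to the smooth locus of $X$. So it contains a one-dimensional integral closed subscheme whose generic point also maps to the smooth locus. Normalizing this subscheme gives a non-degenerate arc $\gamma$ in the branch.

By [BS], a finite model $(W,w)$ of $\gamma$ is singular. In characteristic $0$, this implies that $\Omega_{W/k}$ is not free at $w$. Now apply part (1). ∎

**Sharpness of Theorem A.** The chart cannot be required to be formally smooth on all formal neighbourhoods. By Lemma 4.1, the restriction of such a chart to $Y\times\{\xi\}$ would be a good slice, contrary to Theorem C.

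The passage to the reduced scheme is also necessary. By Theorem B(2) and its proof, every local homomorphism from $\mathcal O_{LX,\alpha}$ to a local ring of some $Y\times\mathbb A^\infty$ kills the nilradical. So no flat morphism $Y\times\mathbb A^\infty\to L^\bullet X$ has a non-reduced point in its image. Such points already occur for the curve $xy=0$ [Ng, §4].
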